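\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\La}{\Lambda}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Calk}{\mathrm{Calk}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\HW}{\mathrm{HW}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\ms}{\mathrm{SS}}
\newcommand{\msh}{\mu\mathrm{sh}}
\DeclareMathOperator*{\colim}{colim}

\title{The chord conjecture for cosphere bundles of connected sums}
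\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Arnol'd's chord conjecture, for every closed Legendrian and every contact form, in the cosphere bundle of any connected sum of two non-simply connected closed manifolds, and in the cosphere bundle of $M\#(S^1\times S^{n-1})$ for an arbitrary closed $n$-manifold $M$. We also prove it over all non-aspherical and all Seifert fibred three-manifolds. The proof attaches to a Legendrian without chords a sheaf which is a local system up to finite dimensional errors, and studies this sheaf on covering spaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $\La$ be a closed Legendrian submanifold of a closed contact manifold, and let $\varphi_t$ be the Reeb flow of a contact form. A \emph{Reeb chord} of $\La$ is a flow line of length $T>0$ which starts and ends on $\La$. Arnol'd's chord conjecture \cite{Arn} predicts that a chord always exists. We say that the conjecture holds for $\La$ if there is a chord for every contact form, and that it holds for a contact manifold if it holds for all of its closed Legendrians.

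Mohnke \cite{Moh} established the conjecture for boundaries of subcritical Weinstein domains, and Zhou \cite{Zho} for boundaries of Liouville domains with vanishing symplectic cohomology. Hutchings and Taubes \cite{HT} settled dimension three. Shelukhin \cite{She} recently treated many contact manifolds which carry a positive loop of contactomorphisms. For the cosphere bundle $S^*M$ of a closed manifold, Bro\'ci\'c, Cant and Shelukhin \cite{BCS} proved the conjecture for the Legendrians isotopic to a conormal. For arbitrary Legendrians it was proved by Guo and Zhou \cite{GZ} when $M$ is $T^3$, $S^1\times S^2$ or $S^3$, and by Bro\'ci\'c and Cant \cite{BC} whenever a product of spheres submerses onto $M$. All of these bases have virtually abelian fundamental group. For other recent approaches see \cite{Rab} and \cite[Appendix B]{HSW}.

In this paper we show that the conjecture holds in full as soon as the base contains a suitable sphere, however complicated the rest of the base may be. Throughout, $M$ is a closed connected manifold of dimension $n$. For $n\ge3$, call an embedded sphere $S^{n-1}\subset M$ \emph{essential} if it is non-separating, or if it cuts $M$ into two pieces neither of which is simply connected. Equivalently, its lifts to the universal cover do not bound compact domains.

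\begin{theorem}\label{thm:main}
Suppose that $n\ge3$ and that $M$ contains an essential sphere. Then every closed Legendrian submanifold of $S^*M$ has a Reeb chord for every contact form.
\end{theorem}

Thus the conjecture holds for $S^*(M_1\#M_2)$ whenever $M_1$ and $M_2$ are not simply connected. It also holds for
\[
S^*\bigl(M\#(S^1\times S^{n-1})\bigr)
\]
with \emph{no} assumption on $M$, so it becomes true over every closed manifold once a single handle is added. The Legendrian need not be fillable, orientable, or of Maslov class zero.

In dimension three the methods give more.

\begin{theorem}\label{thm:three}
Let $M$ be a closed three-manifold.
\begin{enumerate}[label=(\roman*)]
\item If $M$ is not aspherical, or is Seifert fibred, then the chord conjecture holds for $S^*M$.
\item If $M$ is hyperbolic, then it holds for every connected $\La\subset S^*M$ such that the image of $\pi_1(\La)$ in $\pi_1(M)$ has infinite index.
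\end{enumerate}
\end{theorem}

For the product of a circle and a surface, Guo and Zhou proved the conjecture for all Legendrians other than tori and Klein bottles. Part (i) completes their result.

One ingredient of both theorems is the following criterion, which involves only fundamental groups.

\begin{theorem}\label{thm:group}
Let $\La\subset S^*M$ be a closed connected Legendrian. Let $\pi_1(M)\to Q$ be a surjective homomorphism, and let $H\subset Q$ be a subgroup of infinite index which contains the image of $\pi_1(\La)$. The chord conjecture holds for $\La$ in each of the following cases:
\begin{enumerate}[label=(\roman*)]
\item $Q$ has infinitely many ends;
\item $Q$ is a non-elementary word-hyperbolic group and $H$ is quasiconvex;
\item $H\backslash Q/H$ is infinite and the coset graph of $H$ has one end.
\end{enumerate}
\end{theorem}

For instance, (ii) applies to every Legendrian torus over a negatively curved manifold. Case (iii) applies whenever $H_1(\La;\Q)\to H_1(M;\Q)$ has corank at least two.

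We do not prove the conjecture for all cosphere bundles. Our arguments say nothing about simply connected bases. In dimension three they do not settle Sol manifolds, aspherical manifolds with a non-trivial torus decomposition, or the finite index case over hyperbolic manifolds. They also give no bound on the length of the chord.

Here is an outline of the proof. Suppose that $\La$ has no chords. We construct a sheaf $F$ on $M$, microsupported on $\La$, which admits no non-zero morphism to a local system and whose endomorphism ring is $H^*(\La)$. It may help to picture the stalk $F_y$ as generated by the Reeb trajectories from $\La$ to the fibre over $y$. These stalks are infinite dimensional, but they change only by a finite amount when $y$ crosses the front of $\La$. We then distinguish two cases.

If the image of $\pi_1(\La)$ has infinite index, we compare two distant lifts of $\La$ to a covering space. Their fronts are disjoint, so the tensor product of sheaves microsupported on the two lifts acquires no new microsupport. Since there are no chords, this product is an extension of two sheaves, one for each lift. We show that the K\"unneth formula at a single point between the fronts rules this out.

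If the index is finite, we restrict $F$ to the essential sphere. Modulo finite dimensional complexes it becomes a local system, so the generator of $H_*(\Omega S^{n-1})$ acts on it. This produces an endomorphism of $F$, and a commutation relation for this endomorphism shows that the class in $H^1$ dual to the sphere vanishes on $\La$. On a suitable covering space, that contradicts the assumption on the index.

Let us compare this with earlier work. As in \cite{BCS}, the homotopical information is carried by local systems of infinite rank, but here there is no Lagrangian filling on which to put them. We replace the filling by Guillermou's doubling \cite{Gui} and by the wrapping calculus of Kuo and Li \cite{Kuo,KL}. Propositions \ref{prop:ff} and \ref{prop:exist} are a sheaf-theoretic form of the familiar principle that the Orlov functor of a stop without chords is fully faithful; compare \cite{GPS} and \cite[Appendix B]{HSW}. Working modulo finite complexes is borrowed from Efimov \cite{Efi}. The commutation relation is a localized version of an identity in the string topology of spheres \cite{Men}, of the kind used in \cite{BC}. To our knowledge the tensor product argument is new.

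\subsection{Sheaves and local systems}\label{sec:conv}

Our coefficient ring is the commutative graded field $\kk=\F_2[u^{\pm1}]$ with $|u|=1$. Like Guillermou's orbit category, it lets us ignore gradings and signs. Let $\Mod$ be its derived $\infty$-category. Every object is a direct sum of copies of $\kk$, and we call it \emph{finite} if the sum is finite. We write $\Hom$ for mapping complexes and $\Hom^*$ for their cohomology.

For a real analytic manifold $X$, let $\Sh(X)$ be the category of sheaves with values in $\Mod$. Write $\ms(G)\subset S^*X$ for the microsupport at infinity \cite{KS}, and set $DG=\sHom(G,\kk_X)$. For a closed set $Z\subset S^*X$, the subcategory $\Sh_Z(X)$ of sheaves with $\ms(G)\subset Z$ is closed under limits and colimits \cite[\S3]{GV}. Its inclusion has a left adjoint $\iota_Z^*$. The category $\Loc(X)=\Sh_\emptyset(X)$ consists of the local systems, of arbitrary rank.

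A sheaf $G$ is \emph{reduced} if $\Hom(G,E)=0$ for every local system $E$. For any $G$, the fibre $G^\circ$ of $G\to\iota^*_\emptyset G$ is reduced and has the same microsupport as $G$. By adjunction, reduced sheaves are preserved by colimits, by tensor product with local systems, and by $q^*$ and $q_!$ for covering maps $q$. If $G$ is reduced, then $\Hom(E,DG)=0$ for every local system $E$.

Suppose that $G$ is constant along the open simplices of a subanalytic triangulation. It is then a functor $\sigma\mapsto G_\sigma$ on the poset of simplices. We call $G$ \emph{finite} if all its stalks are finite. We call it an \emph{almost local system} if all the maps $G_\sigma\to G_\tau$ have finite cones. Equivalently, on each open star $G$ is an extension of a finite sheaf by a constant one. Two consequences will be used:
\begin{enumerate}[label=(\alph*)]
\item an almost local system on a connected manifold is finite as soon as one of its stalks is finite;
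\item if $G$ is an almost local system, then so are $G^\circ$, $DG$ and the direct summands of $G$, and $\ms(DG)=\ms(G)^a$, where $a$ is the antipodal map.
\end{enumerate}
The statements about $DG$ follow from the corresponding facts for finite sheaves, for which also $DDG=G$.

\subsection{Structure of the paper}

In \S\ref{sec:wrap} we state the results that we quote from microlocal sheaf theory, and in \S\ref{sec:chordless} we apply them to a Legendrian without chords. The tensor product argument and the proof of Theorem \ref{thm:group} occupy \S\ref{sec:distant}. The argument on the sphere is in \S\ref{sec:sphere}. Theorems \ref{thm:main} and \ref{thm:three} are deduced in \S\ref{sec:end}. The sheaf $F$ is constructed in Appendix \ref{app}.

\section{Proofs}

\subsection{Wrapping and microlocalization}\label{sec:wrap}

\subsubsection{Standing assumptions}

All proofs are by contradiction. From now on $\La\subset S^*M$ is a non-empty closed connected Legendrian with no chords for some contact form. We encode the form by a positive $1$-homogeneous Hamiltonian $h$ on $T^*M\setminus 0_M$, with flow $\varphi_t$. The Legendrians $\La_t=\varphi_t(\La)$, $t\in\R$, are then pairwise disjoint. After moving both $\La$ and the contact form by a contact isotopy, we may assume that $M$ and $\La$ are real analytic \cite[Chapter 6]{CE}.

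For a covering $q:Y\to M$ we write $\La_Y\subset S^*Y$ for the full preimage of $\La$. If $q$ is finite, we may replace $(M,\La)$ by $Y$ and a component of $\La_Y$, which again has no chords. The antipodal Legendrian $\La^a$ has no chords for $h(x,-p)$, so every statement below applies to $\La^a$ as well.

\subsubsection{Contact isotopies}

The following facts are due to Guillermou, Kashiwara and Schapira \cite{GKS} and to Kuo \cite{Kuo}. See \cite[\S\S2--3]{KL} for general coefficients.

\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} A contact isotopy $\psi$ of $S^*M$ induces an autoequivalence $K_\psi$ of $\Sh(M)$ with $\ms(K_\psi G)=\psi_1(\ms(G))$. An inequality between Hamiltonians induces a natural \emph{continuation map} between the corresponding functors, and these maps are compatible with composition. We write $K_t$ for the functor given by $\varphi_t$, so there are maps $K_s\to K_t$ for $s\le t$. The family $(K_tG)_t$ is the unique sheaf on $M\times\R$ which restricts to $G$ at $t=0$ and is microsupported in $\{\tau=-h\}$, where $\tau$ is dual to $t$.

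\item\label{W2} Suppose that, during a non-negative isotopy, the moving microsupport of $G$ stays disjoint from $\ms(G')$. Then the continuation map of $G$ induces isomorphisms on $\Hom(G',-)$ and on $\Hom(-,G')$.

\item\label{W3} Let $Z\subset S^*M$ be closed. Let $h_1\le h_2\le\cdots$ be non-negative Hamiltonians, compactly supported in $S^*M\setminus Z$ and tending to infinity at every point there. If $\psi^j$ is the flow of $h_j$ up to time one, then $\iota_Z^*G=\colim_jK_{\psi^j}G$; see \cite[Theorem 1.2]{Kuo} and \cite[\S6.2]{KSZ}. In particular, $G$ is reduced if and only if $\colim_tK_tG=0$.
\end{enumerate}

For small $t$ the kernel of $K_t$ is supported near the diagonal, so $K_t$ lifts to every covering of $M$. By the uniqueness in \ref{W1}, it commutes with $q^*$ and with tensor product by local systems, compatibly with continuation maps. For the same reason $K_\psi=f_*$ when $\psi$ is induced by an isotopy of $M$ from the identity to $f$.

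By \ref{W2}, the cone of a continuation map is reduced. Moreover, its microsupport lies in the support of the isotopy. Indeed, the absence of microsupport in an open set is tested by morphisms from sheaves whose own microsupport lies in that open set \cite[\S3]{GV}, and \ref{W2} applies to these test sheaves.

\subsubsection{Microlocalization}

Let $\msh_\La$ be the sheaf of categories of microlocal sheaves on $\La$, and let $m:\Sh_\La(M)\to\msh_\La(\La)$ be the microlocalization functor. We use the following facts from \cite{Gui}, \cite{GPS} and \cite[\S\S2,4]{KL}.

\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} The functor $m$ is local on $M$, preserves limits and colimits, and $mG$ has support $\ms(G)$. The sheaf of categories $\msh_\La$ is locally constant with stalk $\Mod$. In particular $H^*(\La;\kk)$ acts centrally on $\msh_\La(\La)$, and it is the endomorphism ring of any object of rank one.

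\item\label{M2} For $G,G'\in\Sh_\La(M)$ and small $\epsilon>0$, the map $\Hom(G,G')\to\Hom(G,K_\epsilon G')$ is an isomorphism, and there is a fibre sequence
\[
\Hom(K_\epsilon G,G')\to\Hom(G,G')\to\Hom(mG,mG').
\]

\item\label{M3} For $\mathcal L\in\msh_\La(\La)$ and small $\epsilon>0$, there is a sheaf in $\Sh_{\La\cup\La_\epsilon}(M)$, the \emph{double} of $\mathcal L$, whose microlocalization along $\La$ is $\mathcal L$.
\end{enumerate}

An object of rank one always exists. Indeed, $\msh_\La$ is obtained by extension of scalars from its version over $\F_2$. There the linear autoequivalences of the stalk form the discrete group of shifts, so the twisting is pulled back from the circle by the Maslov class. Over $\kk$ the shift is isomorphic to the identity, and the twisting is trivial.

\subsection{Sheaves on a Legendrian without chords}\label{sec:chordless}

In this section $q:Y\to M$ is any covering.

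\begin{prop}\label{prop:ff}
Let $G,G'\in\Sh_{\La_Y}(Y)$, with $G$ reduced. Then the map $\Hom(G,G')\to\Hom(mG,mG')$ is an isomorphism.
\end{prop}

\begin{proof}
First let $Y=M$. Since $\La_t\cap\La=\emptyset$ for $t\ge\epsilon$, properties \ref{W2} and \ref{W3} give
\[
\Hom(K_\epsilon G,G')=\lim_t\Hom(K_tG,G')=\Hom(\colim_tK_tG,G')=0,
\]
and we conclude by \ref{M2}.

In general, $m$ commutes with $q^*$. It also commutes with $q_!$, which is locally a direct sum. Since $q_!G$ is reduced, the claim follows by adjunction when $G'$ is pulled back from $M$. An arbitrary $G'$ is a direct summand of $q^*q_!G'$.
\end{proof}

\begin{cor}\label{cor:split}
Let $\La_+$ and $\La_-$ be disjoint unions of components of $\La_Y$. Every $T\in\Sh_{\La_+\cup\La_-}(Y)$ fits into a fibre sequence $T_+\to T\to T_-$ with $\ms(T_\pm)\subset\La_\pm$, in which $T_+$ is a direct summand of $T^\circ$.
\end{cor}

\begin{proof}
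The indicator function of $\La_+$ is an idempotent endomorphism of $mT=mT^\circ$. By Proposition \ref{prop:ff} it comes from an idempotent endomorphism of $T^\circ$. This idempotent splits, since the category has countable sums. Let $T_+$ be its image, and let $T_-$ be the cone of $T_+\to T^\circ\to T$.
\end{proof}

The next statement is proved in Appendix \ref{app}.

\begin{prop}\label{prop:exist}
There is a reduced almost local system $F\in\Sh_\La(M)$ such that $mF$ has rank one.
\end{prop}

Fix such a sheaf and put $F_Y=q^*F$. By Proposition \ref{prop:ff} and \ref{M1},
\begin{equation}\label{eq:end}
\Hom^*(F_Y,F_Y)=H^*(\La_Y;\kk).
\end{equation}
For sheaves $A,B$ on $Y$, define the group of \emph{wrapped morphisms}
\[
\HW(A,B)=\colim_{t\to\infty}\Hom^*(A,K_tB).
\]
Wrapped morphisms can be composed with ordinary morphisms on either side, and they can be tensored with the identity of a local system.

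\begin{lemma}\label{lem:wrapped}
Let $G\in\Sh_\La(M)$.
\begin{enumerate}[label=(\roman*)]
\item The map $\Hom^*(q^*G,q^*G)\to\Hom^*(q^*G,K_tq^*G)$ is an isomorphism for all $t\ge0$. Hence both groups equal $\HW(q^*G,q^*G)$.
\item Suppose that $G$ is reduced. Then $\HW(A,q^*G\otimes E)=0$ for every $E\in\Loc(Y)$ and every finite sheaf $A$ on $Y$ with compact support.
\item A finite reduced sheaf in $\Sh_{\La_Y}(Y)$ with compact support is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), write $\Hom(q^*G,K_tq^*G)=\Hom(q_!q^*G,K_tG)$ and apply \ref{M2} and \ref{W2}.

For (ii), put $B=q^*G\otimes E$. The set $\ms(A)$ lies in finitely many conormals. Lengths of chords between two Legendrians are locally critical values of a smooth function. So by Sard's theorem, $\ms(K_tB)$ is disjoint from $\ms(A)$ for almost every $t$. For such $t$ the natural map
\[
\Gamma_c(Y;DA\otimes K_tB)\to\Hom(A,K_tB)
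\]
is an isomorphism \cite[Proposition 5.4.14]{KS}. The left side commutes with colimits, and $\colim_tK_tB=0$ by \ref{W3}.

For (iii), we may push the sheaf forward and assume $Y=M$. Its identity morphism then vanishes by (i) and (ii).
\end{proof}

\subsection{Distant lifts}\label{sec:distant}

\subsubsection{The tensor product argument}

Let $X$ be a covering space of $M$. For a sheaf $G$ on $X$ and an open set $U\subset X$, write $G^U=(G|_U)^\circ$. Say that $G$ is \emph{active at $y$ relative to $U$} if $y\in U$ and the map $(G^U)_y\to G_y$ is non-zero. This notion has three elementary properties.

\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} If $U\subset U'$, then activity relative to $U$ implies activity relative to $U'$. Indeed, $G^U\to G|_U$ factors through $G^{U'}|_U$, because $G^U$ is reduced and the cone of $G^{U'}|_U\to G|_U$ is a local system.

\item\label{A2} On the part of $U$ where $G$ is locally constant, activity is a locally constant condition on $y$. Indeed, $G^U\to G$ is a morphism of local systems there.

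\item\label{A3} If $G$ is reduced and $G_y\ne0$, then $G$ is active at $y$ relative to some relatively compact $U$. To see this, exhaust $X$ by relatively compact open sets $U_j$. The colimit of the sheaves $\iota^*_\emptyset(G|_{U_j})$ is a local system on $X$, so the natural map from $G$ to it is zero. Hence a given non-zero class in $G_y$ dies in $\iota^*_\emptyset(G|_{U_j})_y$ for some $j$, and it lifts to $(G^{U_j})_y$.
\end{enumerate}

The \emph{front} of a Legendrian is its projection to the base.

\begin{lemma}\label{lem:kunneth}
Let $\La_+$ and $\La_-$ be unions of components of $\La_X$ whose fronts $\Phi_+$ and $\Phi_-$ are disjoint, and put $U_\pm=X\setminus\Phi_\mp$. Let $G_+\in\Sh_{\La_+}(X)$ and $G_-\in\Sh_{\La_-^a}(X)$. Then there is no point at which $G_+$ is active relative to $U_+$ and $G_-$ is active relative to $U_-$.
\end{lemma}

\begin{proof}
Put $T=G_+\otimes DG_-$. The second factor is a local system on $U_+$, and the first is a local system on $U_-$. These two sets cover $X$, so $\ms(T)\subset\La_+\cup\La_-$. Let $T_+\to T\to T_-$ be as in Corollary \ref{cor:split}. Write $f_\pm:G_\pm^{U_\pm}\to G_\pm|_{U_\pm}$ for the natural maps.

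On $U_+$ consider
\[
\alpha=f_+\otimes\id:\ G_+^{U_+}\otimes DG_-\to T.
\]
Its source is reduced on $U_+$, and $T_-$ is a local system there. Thus $\alpha$ factors through $T_+$.

On $U_-$, the map $f_-$ and the two evaluation pairings define
\[
\beta:\ T\to D\bigl(DG_+\otimes G_-^{U_-}\bigr).
\]
Its target is the dual of a reduced sheaf on $U_-$, and $T_+$ is a local system there. Thus $\beta$ vanishes on $T_+$.

It follows that $\beta_y\alpha_y=0$ for every $y\in U_+\cap U_-$. All the sheaves involved are locally constant near $y$, so $D$ acts on their stalks as the linear dual. The equation therefore reads
\[
\xi_+(f_+v_+)\cdot\xi_-(f_-v_-)=0
\]
for all classes $v_\pm$ in $(G_\pm^{U_\pm})_y$ and all linear forms $\xi_\pm$ on $(G_\pm)_y$. Since $\kk$ is a graded field, $f_+$ or $f_-$ vanishes at $y$.
\end{proof}

\subsubsection{Two distinguished regions}\label{sec:regions}

Now let $X\to M$ be a connected regular covering with deck group $Q$, equipped with a Riemannian metric lifted from $M$. Let $H\subset Q$ be a subgroup of infinite index containing the image of $\pi_1(\La)$. Then $M_H=X/H$ is non-compact, and $\La$ has a compact lift $\La_H\subset S^*M_H$. Denote its front by $\Phi_H$.

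By Corollary \ref{cor:split}, the pullback of $F$ to $M_H$ has a direct summand $F_+$ with microsupport $\La_H$. Put $F_-=(DF_+)^\circ$, which has microsupport $\La_H^a$. Both are non-zero reduced almost local systems.

Neither $F_+$ nor $F_-$ has compact support. Otherwise it would be finite by \S\ref{sec:conv}(a), contradicting Lemma \ref{lem:wrapped}(iii) for $\La$ or for $\La^a$. Hence $F_\pm$ is a non-zero local system on some unbounded component of $M_H\setminus\Phi_H$. Choose any such component for each sign, and let $\Omega_\pm\subset X$ be its preimage. Let $\Phi\subset X$ be the preimage of $\Phi_H$. Each $\Omega_\pm$ is a union of components of $X\setminus\Phi$, and contains points arbitrarily far from $\Phi$.

\begin{prop}\label{prop:skewer}
There is $R>0$ such that no $g\in Q$ satisfies
\begin{equation}\label{eq:skewer}
d(\Phi,g\Phi)>R,\qquad g\Phi\subset\Omega_+,\qquad g^{-1}\Phi\subset\Omega_-.
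\end{equation}
\end{prop}

\begin{proof}
Let $\tilde F_\pm$ be the pullback of $F_\pm$ to $X$; it is reduced. Let $S_\pm$ be the set of points of $\Omega_\pm$ at distance exactly $1$ from $\Phi$. This set is compact modulo $H$. By \ref{A1}--\ref{A3} there is $R>1$ such that $\tilde F_\pm$ is active at every point of $S_\pm$ relative to the open $R$-neighbourhood of $\Phi$.

Suppose that $g$ satisfies \eqref{eq:skewer}. Choose a path from $\Phi$ to $g\Phi$ whose interior meets neither set. Its interior lies in $\Omega_+\cap g\Omega_-$, so it passes through both $S_+$ and $gS_-$. By \ref{A1} and \ref{A2}, at every interior point of the path $\tilde F_+$ is active relative to $X\setminus g\Phi$, and $g_*\tilde F_-$ is active relative to $X\setminus\Phi$. This contradicts Lemma \ref{lem:kunneth}.
\end{proof}

Condition \eqref{eq:skewer} is modelled on the double skewering of half-spaces in \cite{CS}.

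\subsubsection{Proof of Theorem \ref{thm:group}}

In each case we solve \eqref{eq:skewer} for every $R$.

In case (iii), $M_H$ has one end. So $\Omega_+=\Omega_-$, and this set contains all points sufficiently far from $\Phi$. Since $\Phi$ is compact modulo $H$, only finitely many double cosets $HgH$ have $d(\Phi,g\Phi)$ below a given bound. There are infinitely many double cosets, so \eqref{eq:skewer} has a solution.

Let $\bar X=X\cup\partial X$ be the end compactification in case (i), and the Gromov compactification in case (ii). We claim that there are open sets $V_\pm\subset\bar X$ which meet $\partial X$ and satisfy $V_\pm\cap X\subset\Omega_\pm$.

In case (i) we may take $H$ to be the image of $\pi_1(\La)$, so that $\Phi$ is connected. Choose a compact connected set $C\subset X$ whose complement has at least two unbounded components. Since $\Omega_\pm$ contains arbitrarily large balls, we may translate $C$ into $\Omega_\pm$. Then $\Phi$ lies in one component of $X\setminus C$. Any other unbounded component lies in $\Omega_\pm$, and together with its ends it gives $V_\pm$.

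In case (ii), $\Phi$ is at bounded distance from a quasiconvex orbit $Hx_0$. After translating by elements of $H$, we find $y_j\in\Omega_\pm$ with $d(y_j,x_0)=d(y_j,Hx_0)\to\infty$. By quasiconvexity, the Gromov products at $x_0$ of the $y_j$ with points of $Hx_0$ are bounded. So a limit point $\xi\in\partial X$ of the sequence $y_j$ lies outside the closure of $\Phi$. If $V_\pm$ is a small enough neighbourhood of $\xi$, then geodesics with endpoints in $V_\pm\cap X$ miss $\Phi$. Hence $V_\pm\cap X\subset\Omega_\pm$, which proves the claim.

In both cases $Q$ acts on $\bar X$ as a non-elementary convergence group with limit set $\partial X$. For such an action, the pairs of fixed points of loxodromic elements are dense in $\partial X\times\partial X$; see \cite{Tuk,Woe}. Choose a loxodromic $g$ with attracting point $\xi_+\in V_+$ and repelling point $\xi_-\in V_-$. The set $\Phi$ misses $V_+\cup V_-$, so $g^{\pm j}\Phi$ converges uniformly to $\xi_\pm$ as $j\to\infty$. Sequences at bounded distance from each other have the same limits in $\partial X$, and therefore $d(\Phi,g^j\Phi)\to\infty$. Thus $g^j$ solves \eqref{eq:skewer} for large $j$, contradicting Proposition \ref{prop:skewer}. \qed

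\subsubsection{Infinite cyclic coverings}

When there are two ends we need an additional hypothesis.

\begin{prop}\label{prop:cyclic}
Let $X\to M$ be a connected infinite cyclic covering. Suppose that a closed hypersurface $N$ cuts $X$ into two halves, each of which contains one end and retracts onto $N$. Then $\La$ does not lift to $S^*X$.
\end{prop}

\begin{proof}
Suppose that it does, and apply \S\ref{sec:regions} with $Q=\Z$ and $H=0$. Near each end, $F_+$ and $F_-$ are local systems. If $F_+$ is non-zero near one end and $F_-$ is non-zero near the other, then a large deck transformation contradicts Proposition \ref{prop:skewer}. Hence both sheaves vanish near the same end, and $F_+$ is non-zero near the other end $e$.

It follows that $F_+$ is finite. The cone of $F_-\to DF_+$ is a local system which vanishes near one end, so it is zero. Therefore $F_+=DF_-$. For every local system $E$ of finite rank we obtain
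\[
\Gamma(X;F_+\otimes DE)=\Hom(E,DF_-)=0,\qquad \Gamma_c(X;F_+\otimes DE)=0.
\]
The second equality holds because, by Poincar\'e duality, the dual of its left side is $\Hom(F_+,E)$. Consequently
\begin{equation}\label{eq:infty}
\colim_{C\text{ compact}}H^*(X\setminus C;F_+\otimes DE)=0.
\end{equation}

A far translate of $N$ bounds a closed neighbourhood $Z$ of $e$ on which $F_+$ is a local system. By hypothesis $Z$ is a retract of $X$, so $F_+|_Z$ extends to a local system $E$ of finite rank on $X$. The identity of $E$ is a section of $F_+\otimes DE$ over $Z$ which is non-zero in every stalk. This contradicts \eqref{eq:infty}.
\end{proof}

\subsection{Spheres of codimension one}\label{sec:sphere}

The aim of this section is the following restriction on $\La$.

\begin{prop}\label{prop:sphere}
Let $n\ge3$, let $Y\to M$ be a covering, and let $\Sigma\subset Y$ be an embedded $(n-1)$-sphere with Poincar\'e dual class $c\in H^1(Y;\F_2)$. Suppose that some class $x\in H^{n-1}(Y;\F_2)$ is non-zero on $\Sigma$ and pulls back to zero on $\La_Y$. Then $c$ pulls back to zero on $\La_Y$.
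\end{prop}

Put $d=n-1$. Let $E$ be the local system of rank two on $Y$ defined by the fibre sequence
\begin{equation}\label{eq:E}
\F_2[d-1]\xrightarrow{\ j\ }E\xrightarrow{\ p\ }\F_2\xrightarrow{\ x\ }\F_2[d].
\end{equation}
Tensor products with $E$ are taken over $\F_2$. We keep the letters $j$ and $p$ for the maps obtained by tensoring with the identity of another object.

\subsubsection{Local systems on a sphere}

\begin{lemma}\label{lem:z}
Let $\mathcal D$ be an $\F_2$-linear stable $\infty$-category. Every $\mathcal D$-valued local system $W$ on $\Sigma$ has an endomorphism $z_W$ of degree $1-d$, natural in $W$, such that
\[
z_{W\otimes E}=z_W\otimes\id_E+jp.
\]
\end{lemma}

\begin{proof}
Local systems on $\Sigma$ are modules in $\mathcal D$ over $B=C_*(\Omega S^d;\F_2)$. Since $d\ge2$, this is the free associative algebra $\F_2[z]$ on a generator of cohomological degree $1-d$. In characteristic two, multiplication by $z$ is an endomorphism of the diagonal bimodule $B$. It defines the natural transformation $z_W$.

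Write bimodules as modules over $\F_2[z,z']$, where $z'$ is the right action. The functor $W\mapsto W\otimes E$ is given by a bimodule $B_E$, which by \eqref{eq:E} is an extension of $B$ by $B[d-1]$. This extension does not split, because $x$ is non-zero on $\Sigma$. Such extensions are classified by the Hochschild cohomology group $HH^d(B)$. The two-term resolution of $B$ given by $z+z'$ shows that $HH^*(B)=B\oplus B\partial$ with $\partial$ in degree $d$. Hence $HH^d(B)=\F_2$, and $B_E$ is the unique non-split extension
\[
B_E=\F_2[z,z']/(z+z')^2 .
\]
On this bimodule the transformations $z_{W\otimes E}$, $z_W\otimes\id_E$ and $jp$ are multiplication by $z$, $z'$ and $z+z'$, respectively.
\end{proof}

\subsubsection{Sheaves modulo finite sheaves}\label{sec:calkin}

After a small isotopy we may assume that $\Sigma$ is analytic. Triangulate it so that $A=F_Y|_\Sigma$ is constant along open simplices, and let $\mathcal S$ be the finite poset of simplices. Let $\mathcal C=\Fun(\mathcal S,\Mod)$ be the corresponding category of sheaves on $\Sigma$. Denote by $\bar{\mathcal C}$ and $\Calk$ the Verdier quotients of $\mathcal C$ and $\Mod$ by their finite objects.

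The natural functor
\[
\bar{\mathcal C}\to\Fun(\mathcal S,\Calk)
\]
is fully faithful. Indeed, for a module $V$ let $V_\sigma$ be the constant sheaf with stalk $V$ on the open star of $\sigma$, extended by zero. The functor $V\mapsto V_\sigma$ is left adjoint to the stalk functor at $\sigma$. Both preserve finite objects, so the adjunction descends to the quotients. Morphisms from $V_\sigma$ to $G$ are therefore given by $\Hom_{\Calk}(V,G_\sigma)$ in both categories. Every object of $\mathcal C$ is built from objects $V_\sigma$ by finitely many cones, and the claim follows.

Since $A$ is an almost local system, its image in $\Fun(\mathcal S,\Calk)$ inverts every arrow of $\mathcal S$. In other words, it is a $\Calk$-valued local system on $\Sigma$. The same is true of $A\otimes E$. Lemma \ref{lem:z} thus provides endomorphisms $z_A$ and $z_{A\otimes E}$ in $\bar{\mathcal C}$, with the stated naturality and the stated relation.

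\subsubsection{Proof of Proposition \ref{prop:sphere}}

By \eqref{eq:end} and the hypothesis, $x$ acts by zero on $F_Y$. So the tensor product of $F_Y$ with \eqref{eq:E} splits. Choose morphisms
\[
s:F_Y\to F_Y\otimes E,\qquad r:F_Y\otimes E\to F_Y[d-1]
\]
with $ps=\id$, $rj=\id$ and $rs=0$. Define an operator $\delta$ on $\HW(F_Y,F_Y)$ by
\[
\delta(\phi)=r\circ(\phi\otimes\id_E)\circ s .
\]

First we show that $\delta=0$. By Lemma \ref{lem:wrapped}(i), every $\phi$ is an ordinary endomorphism of $F_Y$. Its microlocalization is multiplication by a class $b\in H^*(\La_Y;\kk)$. This class acts centrally, so $m(\delta\phi)=b\cdot m(rs)=0$. Hence $\delta\phi=0$ by Proposition \ref{prop:ff}.

Next we show that multiplication by $c$ lies in the image of $\delta$. Regard sheaves on $\Sigma$ as sheaves on $Y$, so that $A=F_Y\otimes\kk_\Sigma$. The restriction map $\kk_Y\to\kk_\Sigma$ and the Gysin map $\kk_\Sigma\to\kk_Y[1]$ induce morphisms
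\[
\rho:F_Y\to A,\qquad\gamma:A\to F_Y[1],\qquad\gamma\rho=c\cdot\id .
\]
They intertwine $r$ and $s$ with their restrictions $r_A$ and $s_A$ to $\Sigma$.

By Lemma \ref{lem:wrapped}(ii), the functors $\HW(-,F_Y)$ and $\HW(-,F_Y\otimes E)$ vanish on the finite objects of $\mathcal C$. They therefore descend to $\bar{\mathcal C}$, as do the natural operations of tensoring with $\id_E$ and of composing with $r$. In particular, $\gamma z_A\in\HW(A,F_Y)$ is defined. Put $\phi=\gamma z_A\rho\in\HW(F_Y,F_Y)$. In $\bar{\mathcal C}$, Lemma \ref{lem:z} gives
\[
r_A(z_A\otimes\id_E)s_A=r_A\,z_{A\otimes E}\,s_A+r_A\,jp\,s_A=r_As_A\,z_A+\id_A=\id_A .
\]
It follows that
\[
\delta(\phi)=\gamma\circ r_A(z_A\otimes\id_E)s_A\circ\rho=\gamma\rho=c\cdot\id .
\]
Thus $c\cdot\id$ vanishes in $\HW(F_Y,F_Y)=H^*(\La_Y;\kk)$, as required. \qed

\subsection{Conclusion of the argument}\label{sec:end}

\subsubsection{Proof of Theorem \ref{thm:main}}

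Put $\pi=\pi_1(M)$, and let $X$ be the universal cover. Note that an essential sphere lifts to an essential sphere in every finite covering of $M$.

Suppose first that the image of $\pi_1(\La)$ has infinite index. The group $\pi$ is either $\Z$ or a non-trivial free product. So it has infinitely many ends or is virtually $\Z$. The first possibility contradicts Theorem \ref{thm:group}(i).

For the second, pass to a finite covering so that $\pi=\Z$. Then $\La$ lifts to $S^*X$. A lift $\Sigma\subset X$ of the essential sphere cuts $X$ into two non-compact halves. In each half, choose a properly embedded ray starting on $\Sigma$. Collapsing the complement of a tubular neighbourhood of the ray defines a map from that half to $S^{n-1}$ which has degree one on $\Sigma$. Hence each half retracts onto $\Sigma$. This contradicts Proposition \ref{prop:cyclic}.

Now suppose that the index is finite. After passing to a finite covering, $\pi_1(\La)\to\pi$ is onto. Then for every connected covering $Y$ of $M$, the manifold $\La_Y$ is connected and $\pi_1(\La_Y)\to\pi_1(Y)$ is onto.

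The lifts of the essential sphere to $X$ are the edges of a tree on which $\pi$ acts. Choose $g\in\pi$ which translates along an axis of this tree. One can take a loop crossing the sphere once in the non-separating case, and a product of non-trivial elements of the two free factors in the separating case. An edge of the axis gives a non-separating embedded sphere $\Sigma$ in $Y=X/\langle g^2\rangle$. It projects diffeomorphically to a non-separating sphere in $Y'=X/\langle g\rangle$.

Choose $x'\in H^{n-1}(Y';\F_2)$ which is non-zero on the latter sphere, and let $x$ be its pullback to $Y$. Then $x$ is non-zero on $\Sigma$, and it vanishes on $\La_Y$. Indeed, if $Y$ is non-compact, then $\La_Y$ is a connected open $(n-1)$-manifold. If $Y$ is compact, then $\La_Y\to\La_{Y'}$ is a double covering of closed connected $(n-1)$-manifolds, and so induces zero on top cohomology modulo two.

By Proposition \ref{prop:sphere}, the class $c$ dual to $\Sigma$ vanishes on $\La_Y$. But $c\ne0$ because $\Sigma$ is non-separating, and $\pi_1(\La_Y)\to\pi_1(Y)$ is onto. This contradiction completes the proof. \qed

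\subsubsection{Deck transformations isotopic to the identity}

For Seifert manifolds we need one more lemma. It is an analogue of the triviality of homological Lagrangian monodromy \cite{HLL}, and takes the place of the quasi-dilation argument of \cite{GZ}.

\begin{lemma}\label{lem:deck}
Let $Y\to M$ be a finite covering, and let $f$ be a deck transformation which is isotopic to the identity. Then $f$ acts trivially on $H^*(\La_Y;\F_2)$.
\end{lemma}

\begin{proof}
The Hamiltonian of the induced contact isotopy lies between $-th$ and $th$ for some $t>0$. By \ref{W1}, the continuation map $K_{-t}\to K_t$ factors as $K_{-t}\to f_*\to K_t$. Evaluate on $F_Y=f_*F_Y$. By Lemma \ref{lem:wrapped}(i), the two factors correspond to endomorphisms $\theta'$ and $\theta$ of $F_Y$ with $\theta\theta'=\id$. Naturality gives $\theta\circ f_*\phi=\phi\circ\theta$ for every endomorphism $\phi$. The ring \eqref{eq:end} is commutative and $\theta$ is a unit, so $f_*\phi=\phi$.
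\end{proof}

\subsubsection{Proof of Theorem \ref{thm:three}}

We pass to finite coverings freely, so we may assume that $M$ is orientable.

Suppose that $M$ is not aspherical. If $\pi_1(M)$ is finite, then $M$ is covered by $S^3$ by the Poincar\'e conjecture, and the result is contained in \cite{GZ} and \cite{BC}. Otherwise $\pi_2(M)\ne0$. The sphere theorem gives an embedded sphere which is non-zero in $\pi_2(M)$, and hence in the homology of the universal cover. This sphere is essential, and Theorem \ref{thm:main} applies.

Suppose that $M$ is aspherical and Seifert fibred. We may assume that it is a principal circle bundle over a closed oriented surface $S$ of positive genus \cite{Sco}. After pulling back to a triple covering of $S$, we may also assume that its Euler number is divisible by three. Then $M=Y/(\Z/3)$ for a principal circle bundle $Y$, where $\Z/3\subset S^1$. By Lemma \ref{lem:deck} and the transfer,
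\[
H^*(\La_Y;\F_2)=H^*(\La_Y;\F_2)^{\Z/3}=H^*(\La;\F_2).
\]
Hence $3\chi(\La)=\chi(\La)$, so $\La$ is a torus or a Klein bottle.

If $S$ has genus at least two, the image of $\pi_1(\La)$ in $Q=\pi_1(S)$ is cyclic. This contradicts Theorem \ref{thm:group}(ii). If $S$ is a torus, then $\pi_1(M)$ is $\Z^3$ or a lattice in the Heisenberg group. In the first case the image of $\pi_1(\La)$ has rank at most two. In the second, its image in $\pi_1(S)=\Z^2$ has rank at most one. Either way, $\La$ lifts over an infinite cyclic covering diffeomorphic to $T^2\times\R$, contradicting Proposition \ref{prop:cyclic}. This proves (i).

For (ii), we use the tameness theorem \cite{Ago,CG} and the covering theorem \cite{Can}. Together they show that a finitely generated subgroup of infinite index in the fundamental group of a closed hyperbolic three-manifold is either quasiconvex, or commensurable with the fibre group of a fibration over the circle of a finite covering. The first case contradicts Theorem \ref{thm:group}(ii). The second contradicts Proposition \ref{prop:cyclic}, applied to that finite covering with $N$ a fibre. \qed

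\appendix

\section{Construction of the sheaf}\label{app}

We prove Proposition \ref{prop:exist}. The idea, which goes back to \cite{Gui}, is to start with a double and push one of its two sheets to infinity. Since $\La_t$ may accumulate on $\La$, we must check that this creates nothing new along $\La$.

\subsection{Pushing one sheet to infinity}\label{app:push}

Let $s<a$ and $P\in\Sh_{\La_s\cup\La_a}(M)$. Choose functions $\chi_1\le\chi_2\le\cdots$ on $S^*M$, with values in $[0,1]$ and supported away from $\La_s$, such that:
\begin{itemize}
\item $\chi_j=1$ near $\bigcup_{a\le t\le a+j}\La_t$;
\item the sets $\{\chi_j=1\}$ exhaust $S^*M\setminus\La_s$.
\end{itemize}
This is possible because there are no chords. Put $P_0=P$, and let $P_j$ be the image of $P$ under the functor associated with the Hamiltonian $j\chi_jh$. Then $\ms(P_j)\subset\La_s\cup\La_{a+j}$, and $\colim_jP_j=\iota^*_{\La_s}P$ by \ref{W3}.

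Let $C_{ij}$ be the cone of the continuation map $P_i\to P_j$. As noted in \S\ref{sec:wrap}, it is reduced and has no microsupport on $\La_s$. So $\ms(C_{ij})\subset\La_{a+i}\cup\La_{a+j}$.

Let $Z$ be a finite union of Legendrians $\La_t$ with $t<a+i$, and let $G\in\Sh_Z(M)$. The forward Reeb orbit of $\ms(C_{ij})$ misses $Z$. Hence \ref{W2} and \ref{W3} give
\[
\Hom(C_{ij},G)=\Hom(\colim_tK_tC_{ij},G)=0.
\]
The cone of $P_i\to\iota^*_{\La_s}P$ is $C_{i\infty}=\colim_jC_{ij}$. We conclude that, for all such $Z$,
\begin{equation}\label{eq:orth}
\Hom(C_{i\infty},G)=0\quad\text{for every }G\in\Sh_Z(M).
\end{equation}

\subsection{The microlocalization is unchanged}

Let $\mathcal L\in\msh_\La(\La)$ have rank one, and let $P$ be its double from \ref{M3}. Apply \S\ref{app:push} with $(s,a)=(0,\epsilon)$, and put $Z=\La_0\cup\La_\epsilon$. The sheaf $C_{0\infty}$ lies in $\Sh_Z(M)$, since $P$ and $\iota^*_\La P$ do. The fibre sequence $C_{01}\to C_{0\infty}\to C_{1\infty}$, together with \eqref{eq:orth} for $i=1$, shows that
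\[
C_{0\infty}=\iota_Z^*C_{01}.
\]

Now apply \S\ref{app:push} a second time, to the sheaf $C_{01}$ with $(s,a)=(\epsilon,\epsilon+1)$. By \eqref{eq:orth} for $i=0$, the cone of $C_{01}\to\iota^*_{\La_\epsilon}C_{01}$ has no non-zero morphisms to $\Sh_Z(M)$. Therefore
\[
C_{0\infty}=\iota_Z^*C_{01}=\iota^*_{\La_\epsilon}C_{01}.
\]
This sheaf has no microsupport on $\La$. So $P\to\iota_\La^*P$ is a microlocal isomorphism along $\La$, and $F=(\iota_\La^*P)^\circ$ is a reduced object of $\Sh_\La(M)$ with $mF=\mathcal L$.

\subsection{The sheaf is an almost local system}

Choose a triangulation along whose open simplices all objects of $\Sh_\La(M)$ are constant. The stalk functors on $\Sh_\La(M)$ preserve limits and colimits, and so do the microstalk functors $G\mapsto(mG)_\xi$ for $\xi\in\La$. They are therefore corepresented by compact objects \cite[\S4]{GPS}. Let $P_\xi$ corepresent the microstalk at $\xi$. The right orthogonal of the objects $P_\xi$ is $\Loc(M)$, so they generate the reduced objects of $\Sh_\La(M)$ under colimits.

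For simplices $\sigma\le\tau$, the functor sending $G$ to the fibre of $G_\sigma\to G_\tau$ is corepresented by a compact object. That object is reduced, since the functor vanishes on local systems. Being compact, it is a retract of an object built from finitely many $P_\xi$ by cones \cite{Nee}. All microstalks of $F$ are finite, so the fibre of $F_\sigma\to F_\tau$ is finite. This proves Proposition \ref{prop:exist}. \qed

\end{document}
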